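\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\T{\mathbb T}
\newcommand\HH{\mathbb H}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\len}{length}
\newcommand\step[1]{\par\medskip\noindent\emph{#1}\ }
\numberwithin{equation}{section}

\title[Reality and crystallization of roots under differentiation]{Reality and crystallization of the roots of real polynomials under the flow of differentiation}
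\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Repeated differentiation, real roots, P\'olya--Wiman phenomenon, crystallization, mean field limit.}

\begin{document}
\begin{abstract}
Steinerberger's equation describes the roots of a polynomial that is differentiated many times. Its derivation assumes that the roots are real and locally equally spaced. We prove that differentiation itself produces both properties. Take any sequence of real polynomials of degree $n$, with arbitrary complex roots. For all but countably many $t$, the absolutely continuous mass that the limiting root distribution of the $\lfloor tn\rfloor$-th derivative puts on the real axis is accounted for by roots that are exactly real, simple and locally equally spaced. We then determine the speed of the phenomenon. If the real parts of the roots have bounded density and their distances to the real axis add up to $Y$, then all but $O\big(n\sqrt{(1+Y)/(\eps k)}\big)$ roots of the $k$-th derivative are real, with two adjacent gaps in a ratio within $\eps$ of $1$. The exponents of $n$, $k$, $Y$ and $\eps$ are optimal. Finally, we show that Steinerberger's equation on the circle gives the distribution of the real roots, and their individual gaps, even if no root is real initially.
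\end{abstract}
\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}
\subsection{General introduction}
Consider a polynomial with $n$ real roots and differentiate it $\lfloor tn\rfloor$ times. Steinerberger \cite{St} predicted that the density of the roots solves
\begin{equation}\label{eq:pde}
\boxed{\partial_t u+\frac1\pi\,\partial_x\arctan\Big(\frac{H[u]}{u}\Big)=0,}
\end{equation}
where $H$ is the Hilbert transform. His argument replaces the roots near a given point by an arithmetic progression, an assumption known as crystallization. The convergence of the empirical measures is now established on the line \cite{HK,AGP} and on the circle \cite{KT,Ka,BP}. In particular, Bertucci and Pesce \cite{BP} construct a unique viscosity solution on the circle from any initial probability measure, and obtain it as the limit of the roots. Their proof rests on a comparison principle between ordered configurations, so every root has to be real.

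If some roots are not real, there is no order and no interlacing. Weak convergence of empirical measures is also too coarse, since it cannot distinguish a real root from a root at distance $o(1)$ from the axis. On the other hand, a principle going back to Wiman and P\'olya \cite{Po} says that differentiation drives the zeros of a real function onto the real axis. This leads to two questions. How many roots of a high derivative of a real polynomial are real and evenly spaced? How many derivatives does this take?

We give a general answer to the first question, in terms of the limiting root distribution, and a sharp answer to the second. The tool is a saddle point representation of the $k$-th derivative which has absolute constants and which remains valid when the function has many zeros near the saddle point.

\subsection{Overview of the results}
All polynomials, algebraic or trigonometric, are real on the real axis, and roots are counted with multiplicity. A trigonometric polynomial of degree $n/2$ has $n$ roots in $\C/2\pi\Z$. We write $\T=\R/2\pi\Z$.

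\begin{definition}
Let $0<\eps\le1$. A root $z$ of $g$ is \emph{$\eps$-regular} if it is real and simple, if there are nearest real roots $z^-<z<z^+$ on both sides, and if
\[
\Big|\frac{z^+-z}{z-z^-}-1\Big|\le\eps .
\]
Every other root, in particular every non-real root, is an \emph{$\eps$-defect}. We write $D_\eps(g)$ for the number of $\eps$-defects, and $\Reg_\eps(g,J)$ for the number of $\eps$-regular roots in $J\subset\R$.
\end{definition}

Our first result makes no assumption on the initial roots.

\begin{theorem}\label{thm:general}
Let $f_n$ be any sequence of real algebraic polynomials with $\deg f_n=n$. Let $\mu_{n,t}$ be the counting measure of the roots of $f_n^{(\lfloor tn\rfloor)}$, divided by $n$. The following holds for all $t\in(0,1)$ outside a countable set.

Suppose that $\mu_{n,t}$ converges weakly to a measure $\mu_t$ on $\C$, and let $u_t$ be the density of the absolutely continuous part of $\mu_t|_\R$. Then for every $\eps$ and every interval $J$,
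\[
\liminf_{n\to\infty}\frac1n\Reg_\eps\big(f_n^{(\lfloor tn\rfloor)},J\big)\ge\int_Ju_t .
\]
In particular, if $\mu_t|_\R$ is absolutely continuous, then $f_n^{(\lfloor tn\rfloor)}$ has $n\mu_t(\R)+o(n)$ real roots, and all but $o(n)$ of them are $\eps$-regular.
\end{theorem}

Exceptional times cannot be excluded, because any polynomial of degree $n-\lfloor tn\rfloor$ is a $\lfloor tn\rfloor$-th derivative.

The second result is not asymptotic. If $f$ has roots $z_1,\dots,z_n$, we put
\[
Y=Y(f)=\sum_{j=1}^n|\Im z_j| .
\]
A tight cluster of many more than $k$ roots survives $k$ differentiations, so some control of concentration is needed. For $K\ge2$ we consider the hypothesis
\begin{equation}\tag{$H_K$}\label{HK}
\text{every interval of length }\frac{k}{Kn}\text{ contains the real parts of at most }\frac k{20}\text{ roots.}
\end{equation}
It bounds the density of the real parts at the scale of $k$ roots. It puts no restriction on their finer arrangement, and it allows empty regions.

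\begin{theorem}\label{thm:rate}
Let $f$ be a real trigonometric polynomial with $n$ roots and let $k\ge1$; or let $f$ be a real algebraic polynomial of degree $n$ whose roots have real parts in $[-\pi,\pi]$ and let $1\le k\le n/2$. Under \eqref{HK}, for every $\eps\in(0,1]$,
\[
\boxed{D_\eps\big(f^{(k)}\big)\le C\,n\,\frac{\log K+\sqrt{KY}}{\sqrt{\eps k}},}
\]
where $C$ is an absolute constant.
\end{theorem}

Thus, for bounded $K$, almost all roots are real and crystallized as soon as $k/(1+Y)\to\infty$, however slowly. This threshold and the rate are both optimal.

\begin{theorem}\label{thm:optimal}
There are absolute constants $c,K_0,Y_0>0$ such that the following holds for $n$ even and $k\le cn$.
\begin{enumerate}
\item If $Y_0\le Y\le ck$, there is a real trigonometric polynomial $f$ with $n$ roots, with $Y(f)=Y$ and satisfying $(H_{K_0})$, such that $f^{(k)}$ has at least $c\,n\sqrt{Y/k}$ non-real roots.
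\item If $\eps\le c$, $K\ge K_0$ and $\log K\le c\sqrt{\eps k}$, there is a trigonometric polynomial $f$ with $n$ roots, all real, satisfying \eqref{HK}, such that $D_\eps(f^{(k)})\ge c\,n\log K/\sqrt{\eps k}$.
\end{enumerate}
\end{theorem}

Finally, we remove the assumption of real roots from the derivation of \eqref{eq:pde}, and we obtain the equation at the scale of a single gap.

\begin{theorem}\label{thm:pde}
Let $f_n$ be real trigonometric polynomials with $n$ roots. Assume that $Y(f_n)=o(n)$ and that the empirical measures of the real parts of the roots converge to a probability measure $\mu_0$ on $\T$. Let $k/n\to t>0$, and assume that every atom of $\mu_0$ has mass less than $t$. Then, for every $\eps$:
\begin{enumerate}
\item $D_\eps(f_n^{(k)})=O\big(\sqrt{n(1+Y(f_n))/\eps}\,\big)=o(n)$;
\item the empirical measure of the real roots of $f_n^{(k)}$ converges to the viscosity solution of \eqref{eq:pde} at time $t$ with initial condition $\mu_0$, and this measure has a density $u(t,\cdot)$;
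\item for a version of this density, all but $o(n)$ real roots $z$ satisfy $|n\,u(t,z)(z^+-z)-1|\le\eps$.
\end{enumerate}
\end{theorem}

The condition on atoms is empty for $t>1$, and the theorem is false if an atom has mass greater than $t$ (Remark \ref{rem:atom}). We do not treat the singular part of $\mu_t|_\R$ in Theorem \ref{thm:general}, and we do not claim that the factor $\sqrt K$ in Theorem \ref{thm:rate} is optimal.

\subsection{Structure of the paper}
Section \ref{sec:overview} reviews earlier work and explains the rate. Section \ref{sec:local} studies the $k$-th derivative near one real point. Section \ref{sec:global} adds up the local estimates and proves Theorems \ref{thm:general}, \ref{thm:rate} and \ref{thm:pde}. Section \ref{sec:optimal} proves Theorem \ref{thm:optimal}.

\section{A brief overview of the problem}\label{sec:overview}
\subsection{Non-real roots of successive derivatives}
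By Rolle's theorem, differentiation does not increase the number of non-real roots of a real polynomial. The P\'olya--Wiman conjecture states that a real entire function of order less than $2$ with finitely many non-real zeros has derivatives with only real zeros. It was proved by Craven, Csordas and Smith \cite{CCS}; see also Ki and Kim \cite{KK}. These results concern a fixed function. In our setting the function changes with $n$, and all its roots may be non-real.

The proportion of real zeros has been studied for particular functions. Conrey \cite{Co} showed that the proportion of zeros of the $k$-th derivative of Riemann's $\xi$ function on the critical line tends to $1$ with $k$. Farmer and Yerrington \cite{FY} treated trigonometric polynomials with Gaussian coefficients. Galligo \cite{Ga} proposed a model for the motion of the complex roots of real random polynomials. We do not know of an earlier result of the type of Theorem \ref{thm:general} or \ref{thm:rate} for general real polynomials.

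\subsection{Known results about the flow and about spacings}
For complex roots, a radial analogue of \eqref{eq:pde} was proposed by O'Rourke and Steinerberger \cite{OS}. Limit theorems for independent roots were obtained recently by O'Rourke \cite{OR} and Jalowy \cite{Ja}, and for $k=o(n)$ by Zhu \cite{Zh}. These works identify weak limits. Theorem \ref{thm:general} is complementary, since it converts a weak limit into a count of real roots.

Crystallization was studied systematically by Farmer and Rhoades \cite{FR}. It was proved by Pemantle and Subramanian \cite{PS} for the entire function with Poisson zeros, and by Campbell, O'Rourke and Renfrew \cite{COR} for a class of even entire functions with real zeros. Kiselev and Tan \cite{KT} propagate it from initial roots that are close to the quantiles of a smooth positive density.

The closest result for polynomials is due to Gorin and Kleptsyn \cite{GK}, who obtain a lattice limit in the bulk when all roots are real and $k$ is proportional to $n$. Like \cite{PS,GK}, we start from Cauchy's formula and its saddle point. Theorem \ref{thm:rate} goes further even for $Y=0$: it allows every $k$, it needs no limiting measure, and it counts the defects at all edges and in all sparse regions.

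\subsection{Heuristic of the rate}
This subsection is not used in the proofs. Consider a region with few roots, in which the distant roots contribute a factor close to $e^{Vz}$, with $V$ of order $n$. On the remaining factor, $\partial^k$ acts as
\[
(V+\partial)^k\approx V^k\exp\Big(\frac kV\partial-\frac k{2V^2}\partial^2\Big).
\]
This is a translation composed with a backward heat flow of duration about $k/n^2$. The latter spreads a root of multiplicity $q$ over a length $\sqrt{qk}/n$. So there is room for $n/\sqrt{qk}$ such groups which never meet, and together they hold $n\sqrt{q/k}$ roots.

Each group resembles the roots of a Hermite polynomial, whose consecutive gaps differ by a fraction $1/q$. This suggests taking $q=1/\eps$. If instead the groups are lifted to a height of order $\sqrt{qk}/n$, they stay off the axis, and $Y$ is of order $q$. These are the two examples behind Theorem \ref{thm:optimal}. Theorem \ref{thm:rate} says that no configuration does worse.

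\section{Study of the derivative near a real point}\label{sec:local}
\subsection{Notation}
$\bullet$ The letters $c,C$ and the symbols $\lesssim$, $\asymp$, $O(\cdot)$ refer to positive absolute constants, unless a dependence is stated.

$\bullet$ $\HH$ is the upper half-plane and $d$ is the distance for the metric $|dz|/\Im z$. By the Schwarz--Pick lemma, if $Q$ maps $\HH$ holomorphically into $\HH$ or $-\HH$, then $\log|Q|$ and $\log|\Im Q|$ are $1$-Lipschitz for $d$. Likewise $h(z)\le e^{d(z,z')}h(z')$ for every harmonic $h\ge0$ on $\HH$.

$\bullet$ $\mathcal L$ is the class of real entire functions $f_0$ whose zeros $a_j$ are real, which have at least two distinct zeros, and for which
\[
G(z):=\frac{f_0'(z)}{f_0(z)}=b+\sum_j\Big(\frac1{z-a_j}+\frac{a_j}{1+a_j^2}\Big),\qquad b\in\R,\quad \sum_j\frac1{1+a_j^2}<\infty .
\]
Real-rooted algebraic and trigonometric polynomials have this form, also after multiplication by $e^{Vz}$ with $V$ real. We have $\Im G(z)=-\Im z\sum_j|z-a_j|^{-2}$, so $F:=1/G$ maps $\HH$ into $\HH$. It is not an automorphism, since it has two real zeros.

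\subsection{The saddle point}
Fix $f_0\in\mathcal L$ and $k\ge1$. For $x\in\R$ and $z\in\HH$ let
\[
S_x(z)=\log f_0(z)-k\log(z-x).
\]
The critical points of $S_x$ in $\HH$ are the fixed points of $z\mapsto x+kF(z)$. By the Schwarz--Pick lemma there is at most one, and $|kF'|<1$ there. Let $U$ be the set of $x$ for which it exists, and call it $\omega(x)$. Then $U$ is open, $\omega$ is real analytic and injective, and $\omega'=1/(1-kF'(\omega))$. We put $y=\Im\omega$, $r=|\omega-x|$ and
\[
\rho=\frac{|\Im G(\omega)|}{\pi},\qquad N=\frac{ky^2}{r^2}=\pi y\rho,\qquad \Lambda=y^2|S_x''(\omega)|,\qquad L=\frac{y\Lambda}N=\frac{\Lambda}{\pi\rho}.
\]
The function $\rho$ will be the density of the roots of the $k$-th derivative. Our description will hold on a window of length about $L$, which holds about $\Lambda$ roots.

Since $G(\omega)=k/(\omega-x)$, we have $S_x''(\omega)=k(1-kF'(\omega))/(\omega-x)^2$. Hence $\Lambda=N/|\omega'|$, and
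\begin{equation}\label{eq:identities}
0<\Lambda\le2N,\qquad \rho\,dx=\frac\Lambda\pi\,\frac{|d\omega|}{y},\qquad \frac{\sqrt N}{y}=\frac{|G(\omega)|}{\sqrt k}.
\end{equation}
Moreover, because $\omega$ is a critical point,
\begin{equation}\label{eq:phase}
\frac d{dx}\Im S_x(\omega(x))=\Im\frac k{\omega-x}=-\pi\rho(x).
\end{equation}

\subsection{A path of Gaussian descent}
The next lemma gives Gaussian decay along a whole path around $x_0$, with no assumption on the zeros of $f_0$.

\begin{lemma}\label{lem:path}
Let $x_0\in U$, $S=S_{x_0}$ and $\omega=\omega(x_0)=x_0+re^{i\theta}$, with $\theta\le\pi/2$. Then $|S'(z)|\lesssim\Lambda/y$ for $|z-\omega|\le y/2$. Moreover, there is a $1$-Lipschitz function $\sigma:(0,\pi)\to\R$ with $|\sigma(\varphi)|\le|\varphi-\theta|/10$ such that $z(\varphi)=x_0+re^{\sigma(\varphi)+i\varphi}$ satisfies
\begin{align}
\Re S(z(\varphi))&\le\Re S(\omega)-c\Lambda\,(\varphi-\theta)^2/\theta^2,\label{eq:gauss}\\
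e^{d(z(\varphi),\omega)}&\lesssim\frac\theta\varphi+\frac{\varphi}{\theta(\pi-\varphi)}.\label{eq:dist}
\end{align}
\end{lemma}

\begin{proof}
Take $x_0=0$. The function $z^2G(z)-kz$ vanishes at $\omega$ and $\bar\omega$, so we can write
\begin{equation}\label{eq:factor}
z^2S'(z)=(z-\omega)(z-\bar\omega)\,Q(z),
\end{equation}
where $Q(z)$ is the second divided difference of $z^2G(z)$ at $z,\omega,\bar\omega$. From $z^2/(z-a)=z+a+a^2/(z-a)$ we get
\[
Q(z)=b+\sum_j\Big(\frac{a_j^2}{|\omega-a_j|^2\,(z-a_j)}+\frac{a_j}{1+a_j^2}\Big).
\]
Thus $Q$ maps $\HH$ into $-\HH$. Also $\Lambda=2y^3|Q(\omega)|/r^2$. The bound on $S'$ follows, since $|Q|\asymp|Q(\omega)|$ on the disc in question.

Now write $z=re^\zeta$ with $\zeta=\sigma+i\varphi$, and $q=2rQ$. Then \eqref{eq:factor} becomes
\[
\frac{dS}{d\zeta}=(\alpha+i\beta)\,q,\qquad \alpha=\cosh\sigma\cos\varphi-\cos\theta,\quad\beta=\sinh\sigma\sin\varphi,
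\]
and $|q|\asymp\Lambda/\theta^3$ at $\zeta=i\theta$. We have $|\cos\varphi-\cos\theta|\gtrsim|\varphi^2-\theta^2|$. Hence, for a small absolute $\kappa\le1/10$, the following holds in the cone $|\sigma|\le\kappa|\varphi-\theta|$: the number $\alpha$ has the sign of $\theta-\varphi$, and
\[
|\alpha|\gtrsim|\varphi^2-\theta^2|,\qquad|\beta|\le|\alpha|/2 .
\]
Every point of the cone satisfies \eqref{eq:dist}. Indeed, the metric is $|d\zeta|/\sin\varphi$. Moving vertically from $\theta$ to $\varphi$ costs $|\log(\tan\frac\varphi2/\tan\frac\theta2)|$. Moving horizontally by $\sigma$, at the level where the sine is largest, costs $O(1)$.

For small $\delta>0$, put $\sigma=0$ on $[\theta-\delta,\theta+\delta]$ and continue it on both sides by
\[
\frac{d\sigma}{d\varphi}=\frac\beta\alpha+\kappa\,\frac{\Re q}{|q|}.
\]
As $\varphi$ moves away from $\theta$, the first term decreases $|\sigma|$. So the solution stays in the cone, exists on $(0,\pi)$, and has $|\sigma'|\le1$. Using $(\alpha+i\beta)(\beta/\alpha+i)=i(\alpha^2+\beta^2)/\alpha$ and $\Im q<0$, we find for $|\varphi-\theta|>\delta$
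\[
\frac1\alpha\,\frac{d\Re S}{d\varphi}
=|\Im q|\Big(1+\frac{\beta^2}{\alpha^2}+\kappa\frac{\beta}{\alpha}\frac{\Re q}{|q|}\Big)+\kappa\frac{(\Re q)^2}{|q|}\ \ge\ \kappa|q| .
\]
So $\Re S$ decreases as $\varphi$ moves away from $\theta$. For $\theta/2\le\varphi\le3\pi/4$, estimate \eqref{eq:dist} gives $|q|\gtrsim\Lambda\theta^{-2}/(\varphi+\theta)$. The rate of decrease there is therefore at least $c\Lambda|\varphi-\theta|/\theta^2$. We integrate, use monotonicity for the other values of $\varphi$, and let $\delta\to0$ along a sequence for which the functions $\sigma$ converge. This gives \eqref{eq:gauss}.
\end{proof}

\subsection{Representation of the derivative}
We now consider a function $f$ which may have non-real zeros, and which is comparable to $f_0$ only in a weak sense.

\begin{proposition}\label{prop:rep}
There are absolute constants $\eta_0,\eta_1,C_1>0$ with the following property. Let $f_0\in\mathcal L$ and $x_0\in U$, and let $\omega,y,r,N,\Lambda,L$ be taken at $x_0$. Let $f$ be a real entire function and $m\ge1$. Assume that $\Lambda^2\ge C_1Nm$ and that:
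\begin{itemize}
\item[(a)] there is a harmonic function $h\ge0$ on $\HH$ with $h(\omega)\le m$, such that $|f_0|e^h$ is non-decreasing in $\Im z$, and $|f|\le|f_0|e^h$ on $\{z\in\HH:|z-x_0|\le3r\}$;
\item[(b)] $|f|\ge e^{-m}|f_0|$ at some point of the disc $|z-\omega|\le\eta_1y$.
\end{itemize}
Then the window $I(x_0)=(x_0-\eta_0L,x_0+\eta_0L)$ is contained in $U$. On it we have $|\omega(x)-\omega|\le y/4$, $|\omega'(x)|\asymp y/L$, and
\begin{equation}\label{eq:rep}
f^{(k)}(x)=\mathcal A(x)\,\Re\Big[\exp\Big(-i\pi\int_{x_0}^x\rho\Big)\,B\Big(\frac{x-x_0}L\Big)\Big].
\end{equation}
Here $\mathcal A$ is smooth and positive, and $B$ is holomorphic on $|v|\le8\eta_0$, with
\begin{equation}\label{eq:B}
\max_{|v|\le8\eta_0}|B|\le e^{Cm},\qquad\max_{|v|\le\eta_0}|B|\ge e^{-Cm}.
\end{equation}
If $f=f_0$, then $|B|\asymp1$ on $|v|\le8\eta_0$.
\end{proposition}

\begin{proof}
The statement is invariant under reflection about $x_0$, so we may assume $\theta\le\pi/2$. We use the variables
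\[
z=\omega+yw,\qquad x=x_0+Lv .
\]
We will choose a small constant $\eta$, then $\eta_0$ and $\eta_1$, and $C_1$ last. By \eqref{eq:identities}, $\Lambda\ge C_1m/2$ and $L\le2r$.

\step{Step 1: the contour.}
Let $\lambda=c'\sqrt{\Lambda/N}$, with $c'$ small. Let $\gamma$ consist of the arc $z(\varphi)$, $\lambda\theta\le\varphi\le\pi-\lambda$, of Lemma \ref{lem:path}, and of the two vertical segments joining its ends to $\R$. On $\gamma$ we have $r/3\le|z-x_0|\le3r$. On the arc, $|w|\asymp|\varphi-\theta|/\theta$. On the two segments, $|w|\asymp1$ and $|w|\asymp1/\theta$ respectively.

On the arc, \eqref{eq:dist} gives $h\lesssim m(1+|w|)/\lambda$. Also
\[
\Big(\frac m\lambda\Big)^2\asymp\frac{m^2N}{\Lambda}\le\frac{m\Lambda}{C_1}\le\frac{2\Lambda^2}{C_1^2}.
\]
When we descend one of the segments, the majorant $|f_0|e^h$ does not increase. The factor $|z-x_0|^{-k}$ grows by at most $e^{k\lambda^2\theta^2}$ on the first and $e^{k\lambda^2}$ on the second. Since $k\theta^2\asymp N$, both are at most $\exp(Cc'^2\Lambda|w|^2)$, which \eqref{eq:gauss} absorbs if $c'$ is small.

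Finally, for small complex $v$ and $|z-x_0|\ge r/3$,
\begin{equation}\label{eq:shift}
k\log\frac{z-x_0}{z-x}-k\log\frac{\omega-x_0}{\omega-x}=O\Big(\frac{kL|v|\,y|w|}{r^2}\Big)=O(\Lambda|v||w|).
\end{equation}
Altogether, on $\gamma$,
\begin{equation}\label{eq:tail}
\big|f(z)(z-x)^{-k}e^{-S_x(\omega)}\big|\le\exp\Big[\Lambda\Big(-c|w|^2+C|v||w|+\frac{C}{C_1}(1+|w|)\Big)\Big].
\end{equation}
Let $\mathcal I(v)$ be the integral over $\gamma$, with respect to $w$, of
\[
f(z)(z-x)^{-k}e^{-S_x(\omega)}J(w),\qquad J(w)=\frac{\omega-x}{z-x}.
\]
It is holomorphic for small $v$. Cauchy's formula on $\gamma\cup\bar\gamma$ gives, for small real $v$,
\begin{equation}\label{eq:cauchy}
f^{(k)}(x)=2\Re\Big[\frac{k!}{2\pi i}\,\frac{y}{\omega-x}\,e^{S_x(\omega)}\,\mathcal I(v)\Big].
\end{equation}

\step{Step 2: localization.}
Put $\Phi(w,v)=(S_x(z)-S_x(\omega))/\Lambda$. By Lemma \ref{lem:path} and \eqref{eq:shift}, $\Phi$ is holomorphic and $O(1)$ for $|w|\le1/2$, $|v|\le c$. At the origin,
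\[
\Phi=\partial_w\Phi=0,\qquad|\partial_w^2\Phi|=|\partial_v\partial_w\Phi|=1 .
\]
So for $|v|\le c$ there is a holomorphic critical point $w(v)$, with $w(0)=0$ and $1/2\le|w'|\le2$. For real $v$ it corresponds to $\omega(x)$, which proves the assertions on $U$ and $\omega(x)$. Put $\psi(v)=\Phi(w(v),v)$. Put also $R(w)=f(z)/f_0(z)$. By (a) and Harnack's inequality, $|R|\le e^{3m}$ for $|w|\le1/2$.

Let $\gamma_0$ be the part $|\varphi-\theta|\le c''\theta$ of $\gamma$, viewed in the $w$-plane. For $|w_*|,|v|\le\eta$ put
\[
\Phi_*(w)=\Phi(w_*+w,v)-\Phi(w_*,v)-w\,\partial_w\Phi(w_*,v)=\Phi(w,0)+O(\eta|w|^2).
\]
If $c''$ and then $\eta$ are small, \eqref{eq:gauss} shows that both $\Phi_*(w)$ and $\Phi_*''(0)w^2/2$ have real part at most $-c|w|^2$ on $\gamma_0$. We deform $\gamma_0$ into $w_*+\gamma_0$ and two segments of length $|w_*|$, on which $\Re\Phi\le-c$. On $\gamma\setminus\gamma_0$ we have $|w|\ge c$ and we use \eqref{eq:tail}. The result is
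\begin{equation}\label{eq:loc}
\mathcal I(v)=e^{\Lambda\Phi(w_*,v)}\Big[\int_{\gamma_0}e^{\Lambda\Phi_*(w)}\,e^{\Lambda w\,\partial_w\Phi(w_*,v)}\,(RJ)(w_*+w)\,dw+O(e^{-c\Lambda})\Big].
\end{equation}
Here we also used $\Phi(w_*,v)=O(\eta)$. Fix $\eta_0=\eta/16$. The choice $w_*=w(v)$ gives
\begin{equation}\label{eq:upper}
|\mathcal I(v)|\lesssim\Lambda^{-1/2}e^{\Lambda\Re\psi(v)+3m},\qquad|v|\le8\eta_0 .
\end{equation}

We will need Laplace's method in the following form. Let $E$ be holomorphic on $|w|\le1/4$, with $E(0)=1$ and $|E(w)|\lesssim e^{M|w|^2}$, where $M\ge1$ and $M/\Lambda$ is small enough. Then
\begin{equation}\label{eq:laplace}
\Big|\int_{\gamma_0}e^{\Lambda\Phi_*}E\,dw\Big|\asymp\Lambda^{-1/2}.
\end{equation}
Indeed, Schwarz's lemma gives $|E(w)-1|\lesssim\sqrt M|w|e^{M|w|^2}$. On $\gamma_0$ we also have $|e^{\Lambda\Phi_*}-e^{\Lambda\Phi_*''(0)w^2/2}|\lesssim\Lambda|w|^3e^{-c\Lambda|w|^2}$. So the integral differs from the Gaussian one by $O(\sqrt M/\Lambda)$. The two halves of $\gamma_0$ lie in narrow opposite cones, hence in opposite valleys of the Gaussian. The Gaussian integral therefore has modulus $(2\pi/\Lambda|\Phi_*''(0)|)^{1/2}+O(e^{-c\Lambda})$.

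\step{Step 3: a lower bound at one point.}
The function $R$ may have many zeros near $w=0$, so we cannot apply \eqref{eq:laplace} there. In the spirit of the Wiman--Valiron method \cite{Ha}, we work at a maximum point instead.

Let $M=4m/\eta_1^2$, and let $w_*$ maximize $\log|R(w)|-M|w|^2$ on $|w|\le1/2$. By (b), the maximum is at least $-5m$. Hence $|w_*|\le2\eta_1$ and $|R(w_*)|\ge e^{-5m}$. By maximality,
\[
\big|R(w_*+w)\,e^{-2M\bar w_*w}\big|\le|R(w_*)|\,e^{M|w|^2},\qquad|w|\le1/4 .
\]
The ratio $M/\Lambda$ is small when $C_1$ is large. Since $|\partial_v\partial_w\Phi(0,0)|=1$, there is $v_*=O(\eta_1)$ with
\[
\Lambda\,\partial_w\Phi(w_*,v_*)=-2M\bar w_* .
\]
We choose $\eta_1$ so that $|w_*|,|v_*|\le\eta_0$. We have $w_*-w(v_*)=O(M/\Lambda)$, and so $\Lambda\Phi(w_*,v_*)=\Lambda\psi(v_*)+O(M)$. Now \eqref{eq:loc} and \eqref{eq:laplace} give
\begin{equation}\label{eq:lower}
|\mathcal I(v_*)|\ge\Lambda^{-1/2}e^{\Lambda\Re\psi(v_*)-Cm}.
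\end{equation}
If $f=f_0$, then $R=1$, and we can apply \eqref{eq:loc} and \eqref{eq:laplace} with $w_*=w(v)$ and $M=1$ for every $|v|\le8\eta_0$. This gives $|\mathcal I(v)|\asymp\Lambda^{-1/2}e^{\Lambda\Re\psi(v)}$.

To conclude, let $B(v)$ be a suitable unimodular constant times
\[
\sqrt\Lambda\,e^{-\Lambda\psi(v)}\,\mathcal I(v)\,\frac{\omega-x_0}{\omega-x}.
\]
Then \eqref{eq:upper} and \eqref{eq:lower} give \eqref{eq:B}. Since $S_x(\omega)+\Lambda\psi(v)=S_x(\omega(x))$, formulas \eqref{eq:cauchy} and \eqref{eq:phase} give \eqref{eq:rep}.
\end{proof}

\subsection{Counting the roots in a window}
We count the real zeros of \eqref{eq:rep} through the variation of the argument, at a cost given by the number of zeros of $B$. This is the principle of Levinson's method \cite{Le}.

\begin{proposition}\label{prop:window}
There is an absolute constant $C_2\ge C_1$ such that the following holds. Assume (a), (b) and $\eps\Lambda^2\ge C_2Nm$. Then every interval $J\subset I(x_0)$ contains at least
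\[
\int_J\rho-\frac{Cm}{\sqrt\eps}
\]
zeros $z$ of $f^{(k)}$ which are $\eps$-regular and satisfy $|\rho(z)(z^+-z)-1|\le\sqrt\eps$.
\end{proposition}

\begin{proof}
By \eqref{eq:B} and Jensen's formula, $B$ has $O(m)$ zeros $v_l$ in $|v|\le3\eta_0$. By the maximum principle, $B_1=B/\prod_l(v-v_l)$ also satisfies \eqref{eq:B}. It has no zero in $|v|\le3\eta_0$, so Harnack's inequality shows that the first two derivatives of $\log B_1$ are $O(m)$ on $|v|\le\eta_0$.

Put $\rho_0=\rho(x_0)$, $s=\rho_0(x-x_0)=\Lambda v/\pi$ and $s_l=\Lambda v_l/\pi$. Since $\log|\Im G|$ is $1$-Lipschitz for $d$, on the window we have $1/2\le\rho/\rho_0\le2$ and $\frac d{ds}(\rho/\rho_0)=O(1/\Lambda)$. Away from the $s_l$, let $-\pi\vartheta(s)$ be the argument of the bracket in \eqref{eq:rep}. There the real zeros of $f^{(k)}$ are the points where $\vartheta\in\frac12+\Z$, and
\begin{equation}\label{eq:theta}
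\vartheta'=\frac\rho{\rho_0}+O\Big(\frac m\Lambda+P_1\Big),\qquad
\vartheta''=\frac d{ds}\frac{\rho}{\rho_0}+O\Big(\frac m{\Lambda^2}+P_2\Big),
\end{equation}
where $P_1=\sum_l|\Im(s-s_l)^{-1}|$ and $P_2=\sum_l|s-s_l|^{-2}$. Note that $\int_\R P_1\lesssim m$.

Let $\eps'=c\eps$, with $c$ small. Call a real point $s$ \emph{fine} if
\[
P_1(s)\le\sqrt{\eps'}\quad\text{and}\quad\#\{l:|s-\Re s_l|\le T\}\le\sqrt{\eps'}\,T\ \text{ for all }T>0 .
\]
By the Markov and Hardy--Littlewood inequalities, the other points form a set of measure $O(m/\sqrt\eps)$. The $j$-th closest $s_l$ to a fine point is at distance at least $j/\sqrt{\eps'}$. So within distance $10$ of a fine point, $P_1\le4\sqrt{\eps'}$ and $P_2\le8\eps'$. Since $m/\Lambda\le2\eps/C_2\le\eps'$, we get there
\[
\vartheta'=\rho/\rho_0+O(\sqrt{\eps'}),\qquad\vartheta''=O(\eps').
\]
Hence every real zero within distance $1$ of a fine point, and at distance at least $10$ from the ends of the window, has both required properties.

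Cut $J$ into unit intervals in the variable $s$. Discard the remainder, the intervals within distance $10$ of the ends, and the intervals with no fine point. We discard $O(m/\sqrt\eps)$ intervals, and what is left has $O(m/\sqrt\eps)$ components. Each component contains at least $\int\vartheta'-1$ zeros. The error term in $\vartheta'$ in \eqref{eq:theta} has integral $O(m)$ over the window, and the result follows.
\end{proof}

\section{The system of roots}\label{sec:global}
\subsection{Arbitrary complex roots}
We first show that an arbitrarily short time is enough.

\begin{proposition}\label{prop:short}
Let $g_n$ be real algebraic polynomials whose root counting measures, divided by $n$, converge weakly to a finite measure $\mu$ on $\C$. Let $u$ be the density of the absolutely continuous part of $\mu|_\R$. For each small $s>0$ let $k_n(s)/n\to s$. Then for every $\eps$ and every open interval $J$,
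\[
\liminf_{s\downarrow0}\,\liminf_{n\to\infty}\frac1n\Reg_\eps\big(g_n^{(k_n(s))},J\big)\ge\int_Ju .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: typical points.} For $x\in\R$, let $\nu_s$ be the image of $\mu/s$ under $w\mapsto(w-x)/s$, and let
\[
V_s=\int\frac{x-\Re w}{s^2+|x-w|^2}\,d\mu(w).
\]
For almost every $x$ we have the following three properties.
\begin{itemize}
\item[(i)] $\nu_s(\{|w|\le T\})\le C(x)T$ for all $s$ and $T$.
\item[(ii)] As $s\to0$, $\nu_s$ converges vaguely to $u(x)$ times Lebesgue measure on $\R$.
\item[(iii)] $V_s$ stays bounded as $s\to0$.
\end{itemize}
Property (i) is the maximal theorem for the projection of $\mu$ on $\R$. For (ii), we apply Lebesgue's differentiation theorem to $\mu|_\R$. We also apply the weak maximal inequality to the projection of $\mu|_{\{0<|\Im w|<\delta\}}$, whose mass tends to $0$ with $\delta$. For (iii), the function $z\mapsto\int(z-\Re w+i|\Im w|)^{-1}d\mu(w)$ has non-positive imaginary part on $\HH$, so it has finite vertical limits almost everywhere. Its real part at $x+is$ differs from $V_s$ by at most $\int s(s^2+|x-w|^2)^{-1}d\mu$, which is bounded by (i).

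Fix such an $x$ with $u(x)>0$. Until Step 4, constants may depend on $x$.

\step{Step 2: blow-up.}
Define $\nu_{n,s}$ and $V_{n,s}$ in the same way from the roots of $g_n$. Then $V_{n,s}\to V_s$ as $n\to\infty$. Let
\[
E(z,w)=\log|z-w|-\tfrac12\log(1+|w|^2)+\frac{\Re(z\bar w)}{1+|w|^2}.
\]
The roots are symmetric under conjugation, so
\[
\frac1{sn}\log|g_n(x+sz)|=\text{const}+V_{n,s}\Re z+\int E(z,w)\,d\nu_{n,s}(w).
\]
The map $w\mapsto E(\cdot,w)$ is continuous with values in $L^1$ of any disc, and its norm is $O((1+|w|)^{-2})$. Let $n\to\infty$ and then $s\to0$. By (i) and (ii), the last integral converges in $L^1_{\rm loc}$ to
\[
u(x)\int_\R E(z,w)\,dw=\pi u(x)(|\Im z|-1).
\]
These functions are subharmonic and the limit is continuous. By Hartogs' lemma \cite[Theorem 4.1.9]{Ho}, the corresponding upper bound holds locally uniformly.

Put $\beta=\pi u(x)n$ and $V=nV_{n,s}$, and fix $T,\delta>0$. For $s$ small and then $n$ large, there is thus a constant $A>0$ such that
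\[
|g_n(z)|\le A\,e^{V\Re z+\beta|\Im z|+\delta sn}\quad\text{for }|z-x|\le Ts .
\]
Moreover, the reverse inequality, with $-\delta$ in place of $\delta$, holds at some point of every disc of radius $s/T$ in this region.

\step{Step 3: comparison with a cosine.}
Let $f_0(z)=Ae^{Vz}\cos\beta z$ and $k=k_n(s)$. For $\beta\Im z\ge1$ we have $G(z)=V-i\beta+O(ne^{-2\beta\Im z})$. So, for large $n$ and uniformly in real $x'$,
\[
\omega(x')=x'+\frac k{V-i\beta}+o(1),\qquad\rho=(u(x)+o(1))\,n .
\]
By (iii), $y\asymp r\asymp L\asymp s$ and $\Lambda\asymp N\asymp sn$. Put
\[
h(z)=\delta sn+\log\Big|\frac{\cos(\beta z+i)}{\cos\beta z}\Big| .
\]
On $\HH$ we have $|\cos\beta z|\le e^{\beta\Im z}\le|\cos(\beta z+i)|$. So if $T$ is large, $f=g_n$ satisfies (a) and (b) at $x$ with $m=\delta sn+2$. If $\delta$ is small, Proposition \ref{prop:window} applies. As $\delta$ is arbitrary, for every $a>0$ that is small enough depending on $x$,
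\begin{equation}\label{eq:pointwise}
\liminf_{s\downarrow0}\,\liminf_{n\to\infty}\frac{\Reg_\eps(g_n^{(k)},[x,x+as])}{asn}\ge u(x).
\end{equation}

\step{Step 4: integration.}
The integral of the quotient in \eqref{eq:pointwise} over $\{x:[x,x+as]\subset J\}$ is at most $\Reg_\eps(g_n^{(k)},J)/n$. We conclude by Fatou's lemma, applied as $n\to\infty$, then along any sequence $s\to0$, then along a sequence $a\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For any function $\phi:(0,1)\to\R$, the set of $t$ with $\phi(t)<\liminf_{s\downarrow0}\phi(t+s)$ is countable. Indeed, for such a $t$ there are rationals $p$ and $t'>t$ with $\phi(t)<p$ and $\phi>p$ on $(t,t')$, and the pair $(p,t')$ determines $t$.

We apply this classical fact to
\[
\phi(t)=\liminf_n\frac1n\Reg_\eps\big(f_n^{(\lfloor tn\rfloor)},J\big),
\]
for all rational $\eps$ and all open intervals $J$ with rational ends. Let $t$ lie outside the resulting countable set. Proposition \ref{prop:short}, with $g_n=f_n^{(\lfloor tn\rfloor)}$ and $k_n(s)=\lfloor(t+s)n\rfloor-\lfloor tn\rfloor$, gives $\phi(t)\ge\int_Ju_t$. General $\eps$ and $J$ follow by monotonicity. For the last assertion, note that $\limsup_n\mu_{n,t}(\R)\le\mu_t(\R)$, because $\R$ is closed.
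\end{proof}

\subsection{The curve of saddle points}
In this subsection and the next, $f$ is a real trigonometric polynomial with $n$ roots, or a real algebraic polynomial of degree $n\ge2k$ with $|\Re z_j|\le\pi$. We write $z_j=a_j+ib_j$. Then $f$ is a real constant times $\prod_j\sin\frac{z-z_j}2$ or $\prod_j(z-z_j)$. We define $f_0$ by replacing each $z_j$ by $a_j$, and we assume that every root of $f_0$ has multiplicity less than $k$. This holds under \eqref{HK}.

In the trigonometric case, sums over $j$ now include all the translates by $2\pi\Z$, while integrals and lengths are taken over one period. Put
\begin{equation}\label{eq:Gamma}
\Gamma=\omega(U)=\{z\in\HH:k\Im F(z)=\Im z\}=\Big\{z\in\HH:|G(z)|^2=k\sum_j|z-a_j|^{-2}\Big\}.
\end{equation}
Curves of this kind appear in free probability \cite{Bi}. The next proof combines two classical facts, of which we give a direct derivation. They are the hyperbolic convexity of such fixed point domains (Solynin \cite{So}), and the length bound for hyperbolically convex curves (Brown Flinn \cite{BF}).

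\begin{lemma}\label{lem:curve}
We have $\len\Gamma\lesssim1$, and $\len\big(\Gamma\cap(I\times(0,|I|])\big)\lesssim|I|$ for every interval $I$. Moreover, $\int_U\rho$ is at least the total number of roots of $f^{(k)}$.
\end{lemma}

\begin{proof}
The Nevanlinna representation of $F$ gives
\[
P(\xi,y):=\frac{k\Im F(\xi+iy)}y=p_0+k\int\frac{d\tau(s)}{\xi^2+y^2-2s\xi+s^2}.
\]
Here $\tau\ne0$ is a positive measure on the poles of $F$. The constant $p_0$ is $k/n$ in the algebraic case and $0$ in the trigonometric case. The function $P$ decreases strictly in $y$, to $p_0<1$. Let $\chi(\xi)=\min\{y\ge0:P(\xi,y)\le1\}$. Then $\Gamma$ is the graph of $\chi$ over $\{\chi>0\}$, where $\chi$ is analytic. Since $P(\xi,0)=kF'(\xi)$, this set is a finite union of intervals, modulo $2\pi$ in the trigonometric case.

Now $P$ is a convex function of $(\xi,\xi^2+y^2)$. Hence $\xi^2+\chi^2$ is convex. So $\chi$ is continuous, and $\chi\chi''\ge-(1+\chi'^2)$ where $\chi>0$. There we obtain
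\[
(\chi\arctan\chi')'\ge\chi'\arctan\chi'-1\ge c\sqrt{1+\chi'^2}-C .
\]
The function $\chi\arctan\chi'$ tends to $0$ wherever $\chi$ does. So the length of $\Gamma$ above $[\xi_1,\xi_2]$ is $O(\xi_2-\xi_1+\chi(\xi_1)+\chi(\xi_2))$. Taking for $\xi_1,\xi_2$ the first and last points of $\bar I$ where $\chi\le|I|$ gives the second bound. For the first bound, the boundary terms cancel over a period in the trigonometric case. In the algebraic case, \eqref{eq:Gamma} and $k\le n/2$ confine $\Gamma$ to a disc of absolute radius.

The full graph of $\chi$ avoids the poles of $F$. It also avoids the roots of $f_0$, where $kF'>1$ by the assumption on multiplicities. So $\Theta=\arg f_0-k\arg F$ is continuous along it, and constant on every interval where $\chi=0$. On $\Gamma$ we have $kF(\omega)=\omega-x$, so $d\Theta=-\pi\rho\,dx$ by \eqref{eq:phase}. Thus $\pi\int_U\rho$ is the total variation of $\Theta$. The increment of $\Theta$ is $-\pi n$ over a period in the trigonometric case, and $-\pi(n-k)$ over $\R$ in the algebraic case.
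\end{proof}

For a continuous function $\Psi$ on $\HH$, periodic in the trigonometric case, let $\Psi^*(s)=\sup_{|\Re z-s|<\Im z}|\Psi(z)|$. A point where $|\Psi|>\lambda$ lies in the square above a component of $\{\Psi^*>\lambda\}$. So Lemma \ref{lem:curve} gives the usual Carleson estimate
\begin{equation}\label{eq:carleson}
\len\{z\in\Gamma:|\Psi(z)|>\lambda\}\lesssim|\{\Psi^*>\lambda\}| .
\end{equation}
We use it with two classical facts, valid on the line and on the circle \cite[Chapters I--III]{Gar}. If $\Psi$ is the Poisson or Cauchy integral of a function $\psi$, then $|\{\Psi^*>\lambda\}|\lesssim\|\psi\|_1/\lambda$ and $\|\Psi^*\|_4\lesssim\|\psi\|_4$.

\subsection{The number of defects}
We measure the effect of the imaginary parts by
\[
h(z)=\sum_j\log\frac{\big|z-a_j+i|b_j|\big|}{|z-a_j|},\qquad z\in\HH .
\]
This is the Poisson integral of $\frac12\sum_j\log(1+b_j^2/(s-a_j)^2)$, whose integral is $\pi Y$. By \eqref{eq:carleson}, the part of $\Gamma$ where $h>\lambda$ has length $O(Y/\lambda)$. Therefore
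\begin{equation}\label{eq:kolmogorov}
\int_E\sqrt h\,|dz|\lesssim\sqrt{Y\len E}\qquad\text{for measurable }E\subset\Gamma .
\end{equation}

\begin{lemma}\label{lem:ab}
At every $x_0\in U$, conditions (a) and (b) hold with $m=m(x_0):=C_3(1+h(\omega))$, where $C_3$ is absolute.
\end{lemma}

\begin{proof}
Grouping conjugate roots, we get on $\HH$
\[
|f(z)|=|f_0(z)|\,e^{h(z)}\prod_{b_j>0}\Big|\frac{z-z_j}{z-\bar z_j}\Big| .
\]
The derivative of $\log|f_0|+h$ with respect to $\Im z$ is $\sum_j(\Im z+|b_j|)/|z-a_j+i|b_j||^2>0$. This proves (a).

For (b), let $b_j>0$ and
\[
T_j=\frac{4yb_j}{|\omega-\bar z_j|^2}=1-\frac{|\omega-z_j|^2}{|\omega-\bar z_j|^2}.
\]
The mean of $\log|(z-\bar z_j)/(z-z_j)|$ on the circle $|z-\omega|=\eta_1y$ equals
\[
\log\frac{|\omega-\bar z_j|}{\max(|\omega-z_j|,\eta_1y)}\le\min\Big(-\frac12\log(1-T_j),\ \log\Big(1+\frac2{\eta_1}\Big)\Big)\lesssim T_j .
\]
The pair $z_j,\bar z_j$ contributes $\log(|\omega-\bar z_j|^2/|\omega-a_j|^2)\ge T_j/2$ to $h(\omega)$. So the mean of $\log|f/f_0|$ on the circle is at least $-Ch(\omega)$.
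\end{proof}

\begin{proposition}\label{prop:global}
For every $\eps\in(0,1]$,
\[
D_\eps(f^{(k)})\lesssim\frac1{\sqrt{\eps k}}\int_\Gamma\sqrt{1+h}\;|G|\,|dz| .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:identities}, the right-hand side is comparable to
\[
\mathcal E=\int_\Gamma\sqrt{\frac{Nm}\eps}\,\frac{|d\omega|}y .
\]
Let $U'=\{x\in U:\eps\Lambda^2\ge C_2Nm\}$. By \eqref{eq:identities} again, $\int_{U\setminus U'}\rho\lesssim\mathcal E$.

Cover a compact set $X\subset U'$ by finitely many windows $I(x_i)$ with $x_i\in X$, so that no point lies in more than two of them. Split their union into disjoint intervals $J_i\subset I(x_i)$. By Proposition \ref{prop:window}, $f^{(k)}$ has at least
\[
\int_X\rho-\frac C{\sqrt\eps}\sum_im(x_i)
\]
$\eps$-regular roots. By Proposition \ref{prop:rep}, the arc $\omega(I(x_i))$ has hyperbolic length comparable to $1$. On this arc $N=y|\Im G|$ and $m$ vary by bounded factors, and $m(x_i)\lesssim N(x_i)$ because $x_i\in U'$. So the subtracted term is $O(\mathcal E)$. In the trigonometric case we carry this out on $\R$ over $T$ periods, divide by $T$, and let $T\to\infty$.

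Letting $X$ exhaust $U'$, we find at least $\int_U\rho-C\mathcal E$ regular roots. Lemma \ref{lem:curve} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $\delta=k/(Kn)$ and $G_\delta(z)=G(z+i\delta)$. By \eqref{HK}, for every real $\xi$,
\[
\sum_j\frac{\delta^2}{(\xi-a_j)^2+\delta^2}\le\frac k{10}\sum_{l\ge0}\frac1{1+l^2}\le\frac k4 .
\]
For $z\in\Gamma$, the Cauchy--Schwarz inequality and \eqref{eq:Gamma} now give
\[
|G(z)-G_\delta(z)|\le\sum_j\frac{\delta}{|z-a_j|\,|z+i\delta-a_j|}\le\frac{|G(z)|}{\sqrt k}\cdot\frac{\sqrt k}2 .
\]
So $|G|\le2|G_\delta|$ on $\Gamma$. The function $G_\delta$ is the Cauchy integral of the density $|\Im G_\delta|/\pi$ on $\R$, which has mass $n$ and is at most $Kn$. By \eqref{eq:carleson} and Lemma \ref{lem:curve},
\[
\ell(\lambda):=\len\{z\in\Gamma:|G(z)|>\lambda\}\lesssim\min\Big(1,\frac n\lambda,\frac{K^3n^4}{\lambda^4}\Big).
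\]
Together with \eqref{eq:kolmogorov}, this gives
\[
\int_\Gamma\sqrt{1+h}\,|G|\,|dz|\lesssim\int_0^\infty\Big(\ell(\lambda)+\sqrt{Y\ell(\lambda)}\Big)d\lambda\lesssim n\log K+n\sqrt{KY}.
\]
The theorem follows from Proposition \ref{prop:global}.
\end{proof}

\subsection{Convergence toward the solution of the PDE}
To identify the limit we use \cite[Theorem 1.4]{BP}. It concerns trigonometric polynomials with $n$ distinct real roots whose empirical measures tend to $\mu_0$. It states that the empirical measure of the roots of the $\lfloor tn\rfloor$-th derivative tends to the viscosity solution of \eqref{eq:pde} at time $t$.

\begin{proof}[Proof of Theorem \ref{thm:pde}]
Constants may now depend on $\mu_0$ and $t$, and $n$ is large. By the assumption on atoms, there are $\delta\in(0,1)$ and $\alpha<1$ such that every interval of length $2\delta$ contains at most $\alpha^2k$ of the $a_j$.

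Let $z\in\Gamma$. By the Cauchy--Schwarz inequality and \eqref{eq:Gamma}, the terms $1/(z-a_j)$ with $|a_j-\Re z|\le\delta$ have a sum of modulus at most $\alpha|G(z)|$. The rest of $G(z)=\frac12\sum_{j=1}^n\cot\frac{z-a_j}2$ is $O(n)$. Hence $|G|\lesssim n$ on $\Gamma$. Assertion (1) follows from Proposition \ref{prop:global} and \eqref{eq:kolmogorov}.

Next, $G/n$ converges locally uniformly on $\HH$ to $\mathcal G(z)=\frac12\int\cot\frac{z-a}2\,d\mu_0(a)$. Let $U_t\subset\T$ be the set of $x$ for which $z=x+t/\mathcal G(z)$ has a solution $\omega_t(x)\in\HH$. As before, this solution is unique and simple, and $U_t$ is open. Put $u=|\Im\mathcal G(\omega_t)|/\pi$ on $U_t$ and $u=0$ elsewhere.

By Hurwitz's theorem, $\omega\to\omega_t$ uniformly on any compact arc $J\subset U_t$. On $J$ we thus have $\rho/n\to u$, $\Lambda\asymp N\asymp n$ and $L\asymp1$, with constants depending on $J$. Also $m\lesssim1+Y=o(n)$. So $J$ is covered by a bounded number of windows to which Proposition \ref{prop:window} applies. For every $\eps$, it therefore contains at least $n\int_Ju-o(n)$ real roots that satisfy the inequality in (3).

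We claim that $\int u\ge1$. Let $\eta>0$. By \eqref{eq:identities},
\[
\int_{\{\Lambda\le\eta n\}}\rho\le\sqrt{\frac{2\eta n}k}\int_\Gamma|G|\,|dz|\lesssim n\sqrt\eta .
\]
Where $\Lambda>\eta n$, we have $y\ge N/|G|\gtrsim\eta$. We also have $y\lesssim1$, since $y\le k/|G|$ and $|G|\ge\frac n2\tanh\frac y2$. So these saddle points stay in a compact subset of $\HH/2\pi\Z$. Their limit points solve the limiting equation, and hence the sets $\{\Lambda>\eta n\}$ eventually lie in a fixed compact subset of $U_t$. Since $\int_U\rho\ge n$, we get $\int u\ge1-C\sqrt\eta$, which proves the claim.

There are only $n$ roots in total. It follows that $\int u=1$, that the empirical measure of the real roots converges to $u\,dx$, and that (3) holds. The function $u$ depends only on $\mu_0$ and $t$. Applying this conclusion to a sequence with distinct real roots, and comparing with \cite[Theorem 1.4]{BP}, we identify $u\,dx$ with the viscosity solution.
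\end{proof}

\begin{remark}\label{rem:atom}
Suppose that $\mu_0(\{0\})=\alpha>t$. Choose a real polynomial $P_n$ of degree $d\sim\alpha n$ whose $k$-th derivative has at most one real root. Give $f_n$ the roots of $P_n$ multiplied by a small number $\eta_n$, and suitable other roots that are real and nonzero. If $\eta_n$ is small enough, then $Y(f_n)\to0$, and by Hurwitz's theorem $f_n^{(k)}$ has at least $d-k-1$ non-real roots. So Theorem \ref{thm:pde} fails.
\end{remark}

\section{Optimality of the rate}\label{sec:optimal}
In both constructions, the constant $c$ of Theorem \ref{thm:optimal} is chosen last and as small as needed.

\subsection{Roots that stay off the real axis}
\begin{proof}[Proof of Theorem \ref{thm:optimal} (1)]
Let $\beta=\lfloor c_1n\sqrt{Y/k}\rfloor$, with $c_1$ small. Let $g$ be a real trigonometric polynomial with $n-2\beta$ roots, equally spaced in $[-2,-1]$. Put
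\[
f(z)=g(z)\big(2\cosh(Y/2)+2\cos\beta z\big).
\]
The second factor has $2\beta$ roots, with imaginary parts $\pm Y/(2\beta)$ and equally spaced real parts. So $Y(f)=Y$, and $(H_{K_0})$ holds for large $K_0$.

On $|z|\le1/2$, the function $\phi=n^{-1}\log g$ satisfies $1\lesssim\Re\phi'\le|\phi'|\lesssim1$. For $|x|\le1/3$ and small complex $p$, let $T(x,p)$ be the $k$-th derivative of $g(z)e^{inpz}$ at $x$. Since $k/n$ is small, the equation
\[
\omega=x+\frac{k/n}{\phi'(\omega)+ip}
\]
has a holomorphic solution $\omega(x,p)=x+O(k/n)$. On the circle $z=x+(\omega-x)e^{i\varphi}$, $|\varphi|\le\pi$, the function $g(z)e^{inpz}(z-x)^{-k}$ equals
\[
\exp\big(\Psi+k(e^{i\varphi}-1-i\varphi)+O(k^2\varphi^2/n)\big),\qquad\Psi=n\phi(\omega)+inp\omega-k\log(\omega-x).
\]
Cauchy's formula gives
\[
T(x,p)=\frac{k!}{\sqrt{2\pi k}}\,e^{\Psi}\big(1+O(k/n+k^{-1/2})\big).
\]
We have $\partial_p\Psi=in\omega$ and $\partial_p\omega=O(k/n)$. Writing $\omega_0(x)=\omega(x,0)$, we deduce
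\[
\frac{T(x,\pm\beta/n)}{T(x,0)}=e^{\pm i\beta\omega_0(x)+E_\pm(x)},\qquad|E_\pm|\le C\Big(1+\frac{\beta^2k}{n^2}\Big)\le\frac Y{10},
\]
with $E_\pm$ holomorphic, provided $c_1$ is small and $Y_0$ is large. With $W=-i\beta\omega_0+E_-$, this gives
\[
\frac{f^{(k)}(x)}{T(x,0)}=e^{Y/2}+e^W+e^{-Y/2}+e^{-W+E_++E_-}.
\]
Both $k/n$ and $Y/\beta$ are small, so $iW/\beta$ is uniformly close to the identity. Thus $W$ is univalent on $|x|\le1/8$, and its image contains the disc $|W|\le\beta/20$.

For every odd $l$ with $|l|\le\beta/100$, Rouch\'e's theorem gives a zero of $f^{(k)}$ with $|W-Y/2-i\pi l|<1$. These zeros are not real, because for real $x$ the number $\omega_0(x)$ is real and $|\Re W|\le Y/10$. Their number is comparable to $\beta$.
\end{proof}

\subsection{Roots that do not crystallize}
\begin{proof}[Proof of Theorem \ref{thm:optimal} (2)]
Let
\[
q=\lfloor c_2/\eps\rfloor,\qquad\tau=C_4\frac{\sqrt{qk}}n,\qquad M=\Big\lfloor\frac{\log K}{2\tau}\Big\rfloor,\qquad\xi_l=\frac{50}K(1+\tau)^l ,
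\]
where $C_4$ is large and $c_2\le1$ is fixed below. By the assumptions, $1/q$, $q/k$, $\tau$ and $qM/n$ are small. Also $\xi_M\le1/2$ if $K_0$ is large. Let $f=f_0$ have a root of multiplicity $q$ at each of $\xi_1,\dots,\xi_M$, and $n-qM$ equally spaced roots in $[-50/K,0]$. An interval of length $k/(Kn)$ contains at most $1+k/50+q+\sqrt{qk}\le k/20$ roots, so \eqref{HK} holds.

Fix $l\in[M/4,3M/4]$, and write $\xi=\xi_l$ and $G(z)=q/(z-\xi)+\tilde G(z)$. The equally spaced roots contribute a positive amount of order $n/\xi$ to $V:=\tilde G(\xi)$. The other multiple roots contribute $O(qM/\xi)$. To see this, pair the indices $l\pm j$ and use
\[
\frac1{\xi-\xi_{l+j}}+\frac1{\xi-\xi_{l-j}}=\frac1\xi;
\]
the unpaired roots are at distance at least $\xi/2$ when $K_0$ is large. So $V\asymp n/\xi$. For $|z-\xi|\le\tau\xi/4$ we also have
\[
|\tilde G'(z)|\lesssim\frac n{\xi^2}+\frac q{(\tau\xi)^2},\qquad\text{hence}\qquad\frac{k|\tilde G'(z)|}{V^2}\lesssim\frac kn+\frac1{C_4^2}.
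\]
Put $\ell=\sqrt{qk}/V$, $z=\xi+\ell w$ and $x=\xi-k/V+\ell v$. For complex $|w|,|v|\le3$,
\[
G(z)-\frac k{z-x}=\frac q\ell\Big(\frac1w+w-v+O\Big(\sqrt{\frac qk}+\frac kn+\frac1{C_4^2}\Big)\Big).
\]
For $|v-1|\le1/4$, the saddle point is therefore given by a holomorphic function $w(v)$ that is uniformly close to $(v+i\sqrt{4-v^2})/2$. Since $\pi\rho=-\Im\big(k/(\omega-x)\big)$, for real $|v-1|\le1/10$ we get
\[
\Lambda\asymp N\asymp q,\qquad L\asymp\ell,\qquad\rho\asymp q/\ell,\qquad|\rho'|\asymp\rho^2/q .
\]
These constants do not depend on $c_2$ or $C_4$.

We apply Proposition \ref{prop:rep} at the point $v=1$, with $h=0$ and $m=1$. The function $B$ has no zeros, so \eqref{eq:theta} holds with $P_1=P_2=0$. Thus $\vartheta'\asymp1$ and $|\vartheta''|\asymp1/q$ on an interval containing $\gtrsim q$ roots of $f^{(k)}$. The difference of two consecutive gaps is a second difference of the inverse function of $\vartheta$. So at each of these roots, apart from the first and last, the ratio of the gaps differs from $1$ by $\gtrsim1/q$. If $c_2$ is small, they are $\eps$-defects.

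Different values of $l$ give different roots, because the corresponding saddle points are different. The total number of defects is therefore $\gtrsim qM\asymp n\log K/\sqrt{\eps k}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGP} O.~Arizmendi, J.~Garza-Vargas and D.~Perales, Finite free cumulants: multiplicative convolutions, genus expansion and infinitesimal distributions, \emph{Trans. Amer. Math. Soc.} \textbf{376} (2023), 4383--4420.
\bibitem{BP} C.~Bertucci and V.~Pesce, Improved well-posedness for the limit flow of differentiation of roots of polynomials, arXiv:2602.06826 (2026).
\bibitem{Bi} P.~Biane, On the free convolution with a semi-circular distribution, \emph{Indiana Univ. Math. J.} \textbf{46} (1997), 705--718.
\bibitem{BF} B.~Brown Flinn, Hyperbolic convexity and level sets of analytic functions, \emph{Indiana Univ. Math. J.} \textbf{32} (1983), 831--841.
\bibitem{COR} A.~Campbell, S.~O'Rourke and D.~Renfrew, Universality for roots of derivatives of entire functions via finite free probability, arXiv:2410.06403 (2024).
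\bbibitem{Co} J.~B. Conrey, Zeros of derivatives of Riemann's $\xi$-function on the critical line, \emph{J. Number Theory} \textbf{16} (1983), 49--74.
\bibitem{CCS} T.~Craven, G.~Csordas and W.~Smith, The zeros of derivatives of entire functions and the P\'olya--Wiman conjecture, \emph{Ann. of Math.} \textbf{125} (1987), 405--431.
\bibitem{FR} D.~W. Farmer and R.~C. Rhoades, Differentiation evens out zero spacings, \emph{Trans. Amer. Math. Soc.} \textbf{357} (2005), 3789--3811.
\bibitem{FY} D.~W. Farmer and M.~Yerrington, Crystallization of random trigonometric polynomials, \emph{J. Stat. Phys.} \textbf{123} (2006), 1219--1230.
\bibitem{Ga} A.~Galligo, Modeling complex root motion of real random polynomials under differentiation, arXiv:2205.08747 (2022).
\bibitem{Gar} J.~B. Garnett, \emph{Bounded analytic functions}, revised first edition, Springer, 2007.
\bibitem{GK} V.~Gorin and V.~Kleptsyn, Universal objects of the infinite beta random matrix theory, \emph{J. Eur. Math. Soc.} \textbf{26} (2024); arXiv:2009.02006.
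\bibitem{Ha} W.~K. Hayman, The local growth of power series: a survey of the Wiman--Valiron method, \emph{Canad. Math. Bull.} \textbf{17} (1974), 317--358.
\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem{HK} J.~Hoskins and Z.~Kabluchko, Dynamics of zeroes under repeated differentiation, \emph{Exp. Math.} \textbf{32} (2023), 573--599.
\bibitem{Ja} J.~Jalowy, Heat flow and repeated differentiation of polynomials with i.i.d. roots, arXiv:2609.24867 (2026).
\bibitem{Ka} Z.~Kabluchko, Repeated differentiation and free unitary Poisson process, arXiv:2112.14729 (2021).
\bibitem{KK} H.~Ki and Y.-O. Kim, On the number of nonreal zeros of real entire functions and the Fourier--P\'olya conjecture, \emph{Duke Math. J.} \textbf{104} (2000), 45--73.
\bibitem{KT} A.~Kiselev and C.~Tan, The flow of polynomial roots under differentiation, \emph{Ann. PDE} \textbf{8} (2022), no.~2, paper 16.
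\bibitem{Le} N.~Levinson, More than one third of zeros of Riemann's zeta-function are on $\sigma=1/2$, \emph{Adv. Math.} \textbf{13} (1974), 383--436.
\bibitem{OR} S.~O'Rourke, Repeated differentiation of random polynomials with i.i.d. rotationally invariant roots, arXiv:2609.23909 (2026).
\bibitem{OS} S.~O'Rourke and S.~Steinerberger, A nonlocal transport equation modeling complex roots of polynomials under differentiation, \emph{Proc. Amer. Math. Soc.} \textbf{149} (2021), 1581--1592.
\bibitem{PS} R.~Pemantle and S.~Subramanian, Zeros of a random analytic function approach perfect spacing under repeated differentiation, \emph{Trans. Amer. Math. Soc.} \textbf{369} (2017), 8743--8764.
\bibitem{Po} G.~P\'olya, On the zeros of the derivatives of a function and its analytic character, \emph{Bull. Amer. Math. Soc.} \textbf{49} (1943), 178--191.
\bibitem{So} A.~Yu. Solynin, Hyperbolic convexity and the analytic fixed point function, \emph{Proc. Amer. Math. Soc.} \textbf{135} (2007), 1181--1186.
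\bibitem{St} S.~Steinerberger, A nonlocal transport equation describing roots of polynomials under differentiation, \emph{Proc. Amer. Math. Soc.} \textbf{147} (2019), 4733--4744.
\bibitem{Zh} H.~Zhu, Convergence for small-order derivatives of random polynomials with independent roots, arXiv:2609.15984 (2026).
\end{thebibliography}
\end{document}
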